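# The Baernstein–Loss conjecture for the X-ray and Radon transforms

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1997 Baernstein and Loss conjectured the exact $L^p\to L^q$ norm of the $k$-plane transform on $\mathbb R^n$ for $1<q\le n+1$. We prove their conjecture for all these exponents when $k\le n/2$ or $k=n-1$. This settles it for the X-ray and Radon transforms in every dimension. For the other values of $k$ we prove it for all integer $q$, for all $q$ outside $(1+\frac n2,k+1)$, and for radial functions at every $q$. The central tool is an extension of the Brascamp–Lieb–Luttinger inequality from integer moments to real powers.

## 1. Introduction

### The problem

Let $1\le k\le n-1$, and let $d\theta$ be the invariant probability measure on the Grassmannian $G(n,k)$. Write an affine $k$-plane as $H=y+\theta$ with $y\in\theta^\perp$, and put $d\mu(H)=dy\,d\theta$. By Fubini's theorem,
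$$\int\!\!\int_H F(x,\theta)\,dx\,d\mu(H)=\int_{\mathbb R^n}\int_{G(n,k)}F(x,\theta)\,d\theta\,dx\qquad(F\ge0).\tag{1.1}$$

The $k$-plane transform is $Tf(H)=\int_Hf$. It is the X-ray transform for $k=1$ and the Radon transform for $k=n-1$. It is bounded from $L^p(\mathbb R^n)$ to $L^q(\mu)$ when $1\le q\le n+1$ and $p=nq/(n-k+kq)$ [OS, Dru, C1]. The case $q=1$ is trivial. For $q>1$ set
$$m=\frac n{q-1}\in[1,\infty),\qquad\text{so that}\qquad q=\frac{n+m}{m},\quad p=\frac{n+m}{k+m}.$$

Let $f^*$ be the symmetric decreasing rearrangement of $|f|$. Baernstein and Loss [BL] conjectured the following for $1<q\le n+1$.

**(A)** The norm of $T:L^p\to L^q$ is attained at $f_0(x)=(1+|x|^2)^{-(k+m)/2}$.

**(B)** $\|Tf\|_q\le\|Tf^*\|_q$ for all $f\in L^p$.

To make (A) explicit, let $B^j$ be the open unit ball of $\mathbb R^j$ and put
$$Z_j=\frac{\pi^{j/2}\,\Gamma(\frac m2)}{\Gamma(\frac{j+m}2)}=\int_{\mathbb R^j}(1+|x|^2)^{-\frac{j+m}2}dx=\int_{B^j}(1-|z|^2)^{\frac{m-2}2}dz.$$
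Then $Tf_0(y+\theta)=Z_k(1+|y|^2)^{-m/2}$, and
$$\|f_0\|_p^p=Z_n,\qquad\|Tf_0\|_q^q=Z_k^{q-1}Z_n.\tag{1.2}$$
Hence (A) is the inequality
$$\|Tf\|_q\le\big(Z_k^{\,n}/Z_n^{\,k}\big)^{\frac1{n+m}}\|f\|_p.\tag{1.3}$$

### Previously known results

Conjecture (A) was known in the following cases.

- For $q=2$, Baernstein and Loss [BL] deduced it from Lieb's sharp Hardy–Littlewood–Sobolev inequality [L].
- For $q=n+1$, Christ [C2] proved it for $k=n-1$ and Drouot [Dro] for all $k$. Flock [F1] classified the extremizers.
- For $k=2$, Baernstein and Loss proved it for radial functions, where it is Bliss's inequality [Bl].

Conjecture (B) was known for integer $q$ [C1, BL], which also gives (A) for $k=2$ and integer $q$. See [F2] for a recent account. The recent work [G] concerns the endpoint $n=2$, $q=3$. To my knowledge, neither conjecture was known at a non-integer $q$ for any pair $(n,k)$.

### New results

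Throughout, $1<q\le n+1$.

**Theorem 1.** *Conjecture (A) holds in each of the following cases:*

1. $q\le1+n/2$;
2. $q\ge k+1$, *or $q$ is an integer*;
3. $k=n-1$.

*In particular, it holds for every $q$ if $k\le n/2$ or $k=n-1$. This includes the X-ray and Radon transforms in all dimensions, and every case with $n\le4$.*

**Theorem 2.** *Conjecture (B) holds for every real $q\in[k+1,n+1]$, as well as for integer $q$.*

**Theorem 3.** *For all $n,k,q$, inequality (1.3) holds for radial functions.*

I do not prove (A) for non-radial functions when $n/2<k\le n-2$ and $q$ is a non-integer in $(1+\frac n2,k+1)$. The first such case is $n=5$, $k=3$, $\frac72<q<4$. Nor do I prove (B) for non-integer $q<k+1$.

### Method

The starting point is Wang's proof of the endpoint Born–Jordan estimate [W]. Wang expands a Gaussian-weighted integer moment of a whole parameter average, applies the Brascamp–Lieb–Luttinger (BLL) inequality with the parameters frozen, and computes with sums of Gaussians. Non-integer exponents are then reached by interpolation. The $k$-plane transform is a parameter average of the same type, and BLL underlies the integer case of (B).

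Interpolation would lose the sharp constant. We instead carry out the Gaussian computation moment by moment and obtain an identity that is linear in the integrand. This identity passes to real powers without loss (§2), which gives Theorem 2 (§3). Its two auxiliary dimensions are in the spirit of Royen [R] and Bezdek–Connelly [BC]. A passage from integer to real powers of Gaussian sums also occurs in Bennett–Carbery–Tao [BCT].

Section 4 proves case 1 by restricting a Brenier potential to each plane; see [CNV] for transport proofs of other sharp inequalities. Section 5 treats radial functions, using a symmetry that exchanges $m$ and $n-k$. Section 6 treats hyperplanes by adapting an argument of Busemann [Bu].

We use two standard facts about rearrangement.

**(BLL)** [BLL]. For nonnegative integrable $f_j$ on $\mathbb R$ and vectors $\ell_j\in\mathbb R^d\setminus\{0\}$,
$$\int_{\mathbb R^d}\prod_jf_j(\ell_j\cdot u)\,du\le\int_{\mathbb R^d}\prod_jf_j^*(\ell_j\cdot u)\,du.$$

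**(St)** [Vo]. For $0\le f\in L^1(\mathbb R^n)$, some sequence of successive Steiner symmetrizations of $f$, about hyperplanes through $0$, converges to $f^*$ in $L^1$.

## 2. A Brascamp–Lieb–Luttinger inequality for real powers

Call $q\ge1$ *$d$-admissible* if $q\ge d$ or $q$ is an integer. In either case
$$q(q-1)\cdots(q-r+1)\ge0\qquad\text{for }1\le r\le d+1.\tag{2.1}$$

**Theorem 4.** *Let $q$ be $d$-admissible and let $Q$ be a positive semidefinite quadratic form on $\mathbb R^d$. Let $(Y,\nu)$ be a finite measure space, and let $y\mapsto\ell_y\in\mathbb R^d\setminus\{0\}$ be measurable. Let $(y,z)\mapsto f_y(z)\ge0$ be bounded and measurable on $Y\times\mathbb R$, and zero for $|z|>R$. Then*
$$\int_{\mathbb R^d}\Big(\int_Yf_y(\ell_y\cdot u)\,d\nu(y)\Big)^qe^{-Q(u)}du\le\int_{\mathbb R^d}\Big(\int_Yf_y^*(\ell_y\cdot u)\,d\nu(y)\Big)^qe^{-Q(u)}du.$$

For integer $q$ this follows from (BLL) by expanding the power. The real case rests on the following identity.

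Let $N>d$ and $v_j=(\ell_j,c_j)\in\mathbb R^d\times\mathbb R$ for $1\le j\le N$. Assume that $v_j=(e_j,0)$ for $j\le d$, where $e_1,\dots,e_d$ is the standard basis. On functions of $x\in[0,1]^N$ define
$$\mathcal L=\sum_{\substack{I\subset\{1,\dots,N\}\\|I|=d+1}}\det\big((v_j)_{j\in I}\big)^2\prod_{j\in I}x_j\frac{\partial}{\partial x_j}.$$
For $t\in\mathbb R$ and $u,u',u''\in\mathbb R^d$, define $X(t,u,u',u'')\in[0,1]^N$ by
$$X_j=\exp\big(-(\ell_j\cdot u+c_jt)^2-(\ell_j\cdot u')^2-(\ell_j\cdot u'')^2\big).$$

**Lemma 5.** *Let $\Phi(x)=x_1\cdots x_d\,\Psi(x_{d+1},\dots,x_N)$ with $\Psi\in C^{d+1}([0,1]^{N-d})$, and put*
$$V(t)=\int_{\mathbb R^d}\Phi(X(t,u,0,0))\,du.$$
*Then, for $0\le t_0\le t_1$,*
$$V(t_0)-V(t_1)=\frac2{\pi^d}\int_{t_0}^{t_1}t\int_{\mathbb R^{3d}}(\mathcal L\Phi)\big(X(t,u,u',u'')\big)\,du\,du'\,du''\,dt.\tag{2.2}$$

*Proof.* We have
$$|\Phi|+|\mathcal L\Phi|\le C\|\Psi\|_{C^{d+1}}\,x_1\cdots x_d,\qquad X_1\cdots X_d=e^{-|u|^2-|u'|^2-|u''|^2}.$$
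So both sides of (2.2) are continuous linear functionals of $\Psi\in C^{d+1}$. Polynomials are dense in that space. It therefore suffices to treat a monomial $\Phi=\prod_jx_j^{\kappa_j}$ with $\kappa_1=\dots=\kappa_d=1$.

Put $M=\sum_j\kappa_jv_jv_j^{\mathsf T}$. Its upper left block $M_0=\sum_j\kappa_j\ell_j\ell_j^{\mathsf T}$ is positive definite, with Schur complement $S=\det M/\det M_0$. Completing the square gives
$$V(t)=\pi^{d/2}(\det M_0)^{-1/2}e^{-St^2}.$$

By the Cauchy–Binet formula, $\mathcal L\Phi=(\det M)\,\Phi$. The integrals in $u'$ and $u''$ each contribute $\pi^{d/2}(\det M_0)^{-1/2}$. So the integral over $\mathbb R^{3d}$ in (2.2) equals $\pi^dSV(t)$. Since $-V'(t)=2tSV(t)$, the identity follows. ∎

**Lemma 6.** *Let $q$ be $d$-admissible. For finitely many $w_j,r_j>0$, $c_j\in\mathbb R$ and $\ell_j\in\mathbb R^d$, the function*
$$t\longmapsto\int_{\mathbb R^d}\Big(\sum_jw_j\mathbf 1_{[-r_j,r_j]}(\ell_j\cdot u+c_jt)\Big)^qe^{-|u|^2}du$$
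*is nonincreasing on $[0,\infty)$.*

*Proof.* Number the given data by $j=d+1,\dots,N$. Apply Lemma 5 to $\Psi=\big(\sum_{j>d}h_j(x_j)\big)^q$, where the $h_j$ are smooth, strictly positive and nondecreasing on $[0,1]$.

For $|I|=d+1$, put $I'=I\setminus\{1,\dots,d\}$ and $r=|I'|$. By (2.1),
$$\Big(\prod_{j\in I}x_j\partial_j\Big)\Phi=x_1\cdots x_d\;q(q-1)\cdots(q-r+1)\Big(\sum_{j>d}h_j\Big)^{q-r}\prod_{j\in I'}x_jh_j'(x_j)\ \ge\ 0.$$
Hence $\mathcal L\Phi\ge0$, and $V$ is nonincreasing on $[0,\infty)$. Now let $h_j$ converge boundedly and pointwise to $w_j\mathbf 1_{[\exp(-r_j^2),1]}$, and use dominated convergence. ∎

*Proof of Theorem 4.* By monotone convergence it suffices to treat $Q+\varepsilon|u|^2$ for $\varepsilon>0$. After a linear change of variables we may then assume $Q(u)=|u|^2$.

*Step 1: sums $\sum_jw_j\mathbf 1_{E_j}(\ell_j\cdot u)$, where each $E_j$ is a finite union of disjoint compact intervals.* We use the sliding procedure of [BLL]. Keep the lengths of all intervals fixed and multiply all their centres by $t$. Decrease $t$ from $1$ until two intervals belonging to the same $E_j$ touch. Merge them and start again.

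After finitely many stages each $E_j$ is a single interval. Decreasing $t$ to $0$ then turns it into the centred interval of length $|E_j|$. By Lemma 6, the integral does not decrease at any stage.

*Step 2: finite sums $\sum_if_i(\ell_i\cdot u)$.* A nonnegative step function equals $\sum_jw_j\mathbf 1_{E_j}$ almost everywhere, with nested sets $E_j$ as in Step 1. Its rearrangement is $\sum_jw_j(\mathbf 1_{E_j})^*$. So Step 1 covers step functions.

A bounded, compactly supported $f_i\ge0$ is an $L^1$ limit of uniformly bounded nonnegative step functions. Rearrangement is a contraction in $L^1$, and the image of $e^{-|u|^2}du$ under $u\mapsto\ell_i\cdot u$ has bounded density. Hence both sides of the inequality converge.

*Step 3: the general case.* Normalize $\nu(Y)=1$, and let $y_1,y_2,\dots$ be independent samples from $\nu$. Apply Step 2 to $N^{-1}\sum_{i\le N}f_{y_i}(\ell_{y_i}\cdot u)$ and take expectations. As $N\to\infty$, the law of large numbers for each $u$ and dominated convergence give the theorem. ∎

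## 3. Proof of Theorem 2

Since $|Tf|\le T|f|$, monotone convergence lets us assume that $f\ge0$ is Borel, bounded and compactly supported.

Write $\mathbb R^n=\mathbb R^{n-1}\times\mathbb R$. Almost every $k$-plane is a graph
$$H=\{(y'+\xi,\ a\cdot\xi+b):\xi\in\theta'\}.$$
Here $\theta'\in G(n-1,k)$, $y'\in\mathbb R^{n-1}$ is orthogonal to $\theta'$, $a\in\theta'$ and $b\in\mathbb R$. We compute $\mu$ in these coordinates. Put $\Lambda=(1+|a|^2)^{1/2}$.

Let the direction $\theta$ of $H$ be uniformly distributed. By $O(n-1)$-invariance, the pair $(\theta',a/|a|)$ is uniformly distributed and independent of $|a|$. If $P_\theta$ denotes orthogonal projection onto $\theta$, then $|a|^2/(1+|a|^2)=|P_\theta e_n|^2$ has the beta distribution with parameters $(\frac k2,\frac{n-k}2)$. Hence $d\theta=c\,\Lambda^{-n}da\,d\theta'$, with $c=c(n,k)$.

The surface element on $H$ is $\Lambda\,d\xi$. For fixed $\theta$, Lebesgue measure on $\mathbb R^n$ is $d\xi\,dy'\,db$, so $dy=\Lambda^{-1}dy'\,db$. Therefore
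$$\|Tf\|_q^q=c\iint\left[\int_{\theta'\times\mathbb R}\Big(\int_{\theta'}f(y'+\xi,a\cdot\xi+b)\,d\xi\Big)^q\frac{da\,db}{(1+|a|^2)^{\delta}}\right]dy'\,d\theta',\tag{3.1}$$
where $\delta=(n+1-q)/2\ge0$. For $\delta=0$ the weight is $1$. For $\delta>0$ it is a mixture of Gaussians:
$$(1+|a|^2)^{-\delta}=\frac1{\Gamma(\delta)}\int_0^\infty\tau^{\delta-1}e^{-\tau}e^{-\tau|a|^2}d\tau.$$

Fix $\theta',y',\tau$, and apply Theorem 4 with $Y$ a large ball in $\theta'$ and
$$d=k+1,\quad u=(a,b),\quad\ell_\xi=(\xi,1),\quad f_\xi=f(y'+\xi,\cdot),\quad Q(u)=\tau|a|^2.$$
(Take $Q=0$ if $\delta=0$.) By (3.1), Steiner symmetrization in the direction $e_n$ does not decrease $\|Tf\|_q$. By rotation invariance, the same holds in every direction.

Let $f_j\to f^*$ be the sequence given by (St). The $f_j$ are uniformly bounded and supported in a fixed ball, so the $Tf_j$ are uniformly bounded. By (1.1), $Tf_j\to Tf^*$ in $L^1(\mu)$, and hence in $L^q(\mu)$. Thus $\|Tf\|_q\le\|Tf^*\|_q$. ∎

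## 4. Proof of Theorem 1, case 1

Here $q\le1+n/2$, that is, $m\ge2$.

For a positive definite matrix $A$, let $A|_\theta$ be the restriction of its quadratic form to $\theta$. We use the Furstenberg–Tzkoni formula [FT]:
$$\int_{G(n,k)}\det(A|_\theta)^{-n/2}\,d\theta=(\det A)^{-k/2}.\tag{4.1}$$

We also use two facts about convex functions, with Hessians taken in the almost-everywhere sense of Alexandrov; see [M, §4] and [Vi, Chapters 2 and 4].

**(T1)** (Brenier, McCann.) Let $\rho_0,\rho_1\ge0$ be compactly supported integrable functions on $\mathbb R^n$ with the same positive integral. Then there is a convex $\varphi:\mathbb R^n\to\mathbb R$ with $\rho_0=\rho_1(\nabla\varphi)\det D^2\varphi$ almost everywhere on $\{\rho_0>0\}$.

**(T2)** If $\psi:\mathbb R^k\to\mathbb R$ is convex and $\omega\ge0$ is Borel, then $\int\omega(\nabla\psi)\det D^2\psi\le\int\omega$.

We may assume that $f\ge0$ is Borel, bounded and compactly supported, with $\int f^p=Z_n$. Apply (T1) with $\rho_0=f^p$ and $\rho_1(z)=(1-|z|^2)^{(m-2)/2}\mathbf 1_{B^n}(z)$. Put
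$$A=D^2\varphi,\qquad B=I-\nabla\varphi\,\nabla\varphi^{\mathsf T}.$$
There is a Borel set $\Omega$ of full measure in $\{f>0\}$ on which $\varphi$ is twice differentiable, $A$ and $B$ are positive definite, and
$$f^p=\det A\,(\det B)^{(m-2)/2}.\tag{4.2}$$
Replace $f$ by $f\mathbf 1_\Omega$. By (1.1), this changes $Tf$ only on a null set. For $x\in\Omega$ define
$$J(x,\theta)=\det(A|_\theta)\,\det(B|_\theta)^{(m-2)/2}>0.$$

*Estimate on each plane.* Let $H=y+\theta$. At points of $H\cap\Omega$, the convex function $\varphi|_H$ has gradient $P_\theta\nabla\varphi$ and Hessian $A|_\theta$. Also $\det(B|_\theta)=1-|P_\theta\nabla\varphi|^2$. So (T2) gives $\int_{H\cap\Omega}J\,dx\le Z_k$. Since $q-1=n/m$, Hölder's inequality yields
$$(Tf(H))^q\le Z_k^{q-1}\int_{H\cap\Omega}f^q\,J^{-n/m}\,dx.\tag{4.3}$$

*Estimate at each point.* We have
$$J^{-n/m}=\big(\det(A|_\theta)^{-n/2}\big)^{2/m}\big(\det(B|_\theta)^{-n/2}\big)^{1-2/m}.$$
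Because $m\ge2$, Hölder's inequality applies. With (4.1) and (4.2) it gives
$$\int J^{-n/m}\,d\theta\le\big(\det A\,(\det B)^{(m-2)/2}\big)^{-k/m}=f^{-pk/m}.\tag{4.4}$$

Integrate (4.3) over all planes, and use (1.1), (4.4) and $q-pk/m=p$. We obtain
$$\|Tf\|_q^q\le Z_k^{q-1}\int f^p=Z_k^{q-1}Z_n.$$
By (1.2), this is (A). ∎

## 5. Radial functions

Let $\alpha,\beta,\gamma>0$ be real and let $\Sigma=\alpha+\beta+\gamma$. In this section $p=\Sigma/(\alpha+\gamma)$ and $q=\Sigma/\gamma$. Let $K(\alpha,\beta,\gamma)$ be the norm of
$$\mathcal IF(s)=\int_s^\infty F(r)(r-s)^{\alpha-1}dr$$
as an operator from $L^p\big((0,\infty),r^{\alpha+\beta-1}dr\big)$ to $L^q\big((0,\infty),s^{\beta-1}ds\big)$.

Write $\mathrm B$ for the beta function. For $F_0(r)=(1+r)^{-\alpha-\gamma}$ we have $\mathcal IF_0(s)=\mathrm B(\alpha,\gamma)(1+s)^{-\gamma}$, and so
$$\|F_0\|_p^p=\mathrm B(\alpha+\beta,\gamma),\qquad\|\mathcal IF_0\|_q^q=\mathrm B(\alpha,\gamma)^{q-1}\,\mathrm B(\alpha,\beta)\,\mathrm B(\alpha+\beta,\gamma).\tag{5.1}$$
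The ratio $K_0=\|\mathcal IF_0\|_q/\|F_0\|_p$ therefore satisfies
$$K_0^{\Sigma}=\frac{\Gamma(\alpha)^{\Sigma}\,\Gamma(\Sigma)^{\alpha}\,\Gamma(\beta)^{\gamma}\,\Gamma(\gamma)^{\beta}}{\Gamma(\alpha+\beta)^{\alpha+\gamma}\,\Gamma(\alpha+\gamma)^{\alpha+\beta}}.\tag{5.2}$$

**Proposition 7.** *If $\max(\beta,\gamma)\ge1$, then $K=K_0$.*

*Proof. Case $\gamma\ge1$.* By density and Fatou's lemma, it suffices to treat positive continuous $F$. Normalize $\|F\|_p^p=\mathrm B(\alpha+\beta,\gamma)$. Matching cumulative integrals defines an increasing $C^1$ bijection $\zeta:(0,\infty)\to(0,1)$ with
$$(\zeta/r)^{\alpha+\beta-1}(1-\zeta)^{\gamma-1}\zeta'=F^p.\tag{5.3}$$
For $0<\tau<1$ put
$$J(r,\tau)=(\zeta/r)^{\alpha-1}\,\big[\tau\zeta'+(1-\tau)\zeta/r\big]\,\big[\tau(1-\zeta)+1-\tau\big]^{\gamma-1}.$$

Fix $s>0$ and let $\tau=1-s/r$. The function $\eta(r)=\zeta(r)(1-s/r)$ increases from $0$ to $1$ on $(s,\infty)$, and
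$$\eta^{\alpha-1}(1-\eta)^{\gamma-1}\eta'=J(r,\tau)\,(r-s)^{\alpha-1}.$$
Hence $\int_s^\infty J\,(r-s)^{\alpha-1}dr=\mathrm B(\alpha,\gamma)$. By Hölder's inequality,
$$(\mathcal IF(s))^q\le\mathrm B(\alpha,\gamma)^{q-1}\int_s^\infty F^qJ^{1-q}(r-s)^{\alpha-1}dr.$$
Integrate against $s^{\beta-1}ds$ and substitute $s=r(1-\tau)$. Since $q-1=(\alpha+\beta)/\gamma$,
$$\|\mathcal IF\|_q^q\le\mathrm B(\alpha,\gamma)^{q-1}\int_0^\infty F^q\,r^{\alpha+\beta-1}\int_0^1J^{-\frac{\alpha+\beta}\gamma}\tau^{\alpha-1}(1-\tau)^{\beta-1}d\tau\,dr.\tag{5.4}$$

To the two brackets in $J$, apply Hölder's inequality with weights $1/\gamma$ and $1-1/\gamma$, followed by Euler's integral
$$\int_0^1\frac{\tau^{\alpha-1}(1-\tau)^{\beta-1}}{(\tau x+(1-\tau)y)^{\alpha+\beta}}\,d\tau=\mathrm B(\alpha,\beta)\,x^{-\alpha}y^{-\beta}\qquad(x,y>0).$$
The inner integral in (5.4) is then at most
$$\mathrm B(\alpha,\beta)\Big[(\zeta/r)^{(\alpha-1)(\alpha+\beta)+\beta}\,(\zeta')^{\alpha}\,(1-\zeta)^{\alpha(\gamma-1)}\Big]^{-1/\gamma}=\mathrm B(\alpha,\beta)\,F^{-p\alpha/\gamma}.$$
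Here we used (5.3) and $(\alpha-1)(\alpha+\beta)+\beta=\alpha(\alpha+\beta-1)$. Since $q-p\alpha/\gamma=p$, comparison with (5.1) gives $\|\mathcal IF\|_q\le\|\mathcal IF_0\|_q$.

*Case $\beta\ge1$.* By (5.2), $K_0$ is symmetric in $\beta$ and $\gamma$. It suffices to show that $K$ is too. By duality, $K$ is the supremum of
$$\iint_{0<s<r}F(r)G(s)(r-s)^{\alpha-1}s^{\beta-1}\,ds\,dr$$
over $F,G\ge0$ satisfying
$$\int_0^\infty F^{\frac\Sigma{\alpha+\gamma}}r^{\alpha+\beta-1}dr=\int_0^\infty G^{\frac\Sigma{\alpha+\beta}}s^{\beta-1}ds=1.$$
Put $\tilde F(r)=r^{-\alpha-\beta}G(1/r)$ and $\tilde G(s)=s^{-\alpha-\gamma}F(1/s)$. The substitution $(r,s)\mapsto(1/s,1/r)$ turns the double integral into
$$\iint_{0<s<r}\tilde F(r)\tilde G(s)(r-s)^{\alpha-1}s^{\gamma-1}\,ds\,dr.$$
The constraints become
$$\int_0^\infty\tilde F^{\frac\Sigma{\alpha+\beta}}r^{\alpha+\gamma-1}dr=\int_0^\infty\tilde G^{\frac\Sigma{\alpha+\gamma}}s^{\gamma-1}ds=1.$$
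Thus $K(\alpha,\beta,\gamma)=K(\alpha,\gamma,\beta)$. ∎

**Proof of Theorem 3, and of case 2 of Theorem 1, for $k\le n-2$.** Take
$$(\alpha,\beta,\gamma)=\Big(\frac k2,\frac{n-k}2,\frac m2\Big).$$
The exponents $p,q$ then agree with those of §1. If $f(x)=F(|x|^2)$, then $Tf(y+\theta)$ is a constant multiple of $\mathcal IF(|y|^2)$. In polar coordinates, $\|Tf\|_q/\|f\|_p$ is a constant multiple of $\|\mathcal IF\|_q/\|F\|_p$, and $f_0$ corresponds to $F_0$.

Since $\beta\ge1$, Proposition 7 proves (1.3) for radial $f$. If $q\ge k+1$ or $q$ is an integer, Theorem 2 extends it to all $f$. ∎

For $k=n-1$, both statements follow from case 3, which we prove next.

## 6. Proof of Theorem 1, case 3

Let $k=n-1$. By case 1 we may assume $1\le m<2$. Let $\sigma$ be the uniform probability measure on $S^{n-1}$. For unit vectors $\omega_1,\dots,\omega_n$, write
$$\Delta=|\det(\omega_1,\dots,\omega_n)|,\qquad D_s=\int\Delta^s\,d\sigma^{\otimes n}.$$

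The first lemma is a form of Busemann's random simplex inequality [Bu]. We include the short proof.

**Lemma 8.** *For Borel $h\ge0$ on $S^{n-1}$,*
$$D_m\Big(\int h\,d\sigma\Big)^{n+m}\le\int\Delta^m\prod_{i=1}^nh(\omega_i)^{\frac{n+m}n}\,d\sigma^{\otimes n}.$$

*Proof.* We may assume that $h$ is bounded. The set $E=\{r\omega:0\le r\le h(\omega)^{1/n}\}$ has volume $|B^n|\int h\,d\sigma$. In polar coordinates, the right side of the inequality is a constant multiple of
$$W(E)=\int_{E^n}|\det(x_1,\dots,x_n)|^m\,dx_1\cdots dx_n.$$
Equality holds for constant $h$. So it suffices to show that the centred ball minimizes $W$ among bounded sets of given volume.

Fix the first $n-1$ coordinates of each $x_i$. The determinant is then a linear form in the last coordinates. By (BLL), Steiner symmetrization of $E$ does not decrease the measure of $E^n\cap\{|\det|\le\lambda\}$, for any $\lambda>0$. Hence it does not increase $W$. Finally, $W$ is continuous under $L^1$ convergence of subsets of a fixed ball, so (St) completes the proof. ∎

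Extremal problems like the next one are studied in [BCM, BrL]. We deduce the version we need from [ALOV].

**Lemma 9.** *Let $0<s\le2$. For every probability measure $\nu$ on $S^{n-1}$,*
$$P(\nu):=\int\Delta^s\,d\nu^{\otimes n}\le D_s.$$

*Proof.* By [ALOV, Corollary 1.8], for every positive semidefinite matrix $L$, the polynomial
$$\sum_{|I|=n}(\det L_I)^{s/2}\prod_{i\in I}x_i$$
is log-concave or identically zero. Here the $L_I$ are the principal submatrices. (Log-concavity at $(1,\dots,1)$ for all $L$ gives it on the whole positive orthant, by diagonal rescaling of $L$.)

Taking $L$ to be a Gram matrix shows that $P$ is log-concave on finitely supported measures. So for finitely supported $\nu$ and rotations $O_1,\dots,O_N$, rotation invariance of $P$ gives
$$P(\nu)\le P\Big(\frac1N\sum_{i=1}^N(O_i)_*\nu\Big).$$
Choose a sequence $(O_i)$ that is equidistributed in $SO(n)$. The averages then converge weakly to $\sigma$. Since $P$ is weakly continuous, $P(\nu)\le P(\sigma)$. Weak approximation extends this to all $\nu$. ∎

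Parametrize hyperplanes as $\{x:x\cdot\omega=t\}$, with measure $d\sigma(\omega)\,dt$. The adjoint of $T$ is
$$T^*g(x)=\int g(\omega,x\cdot\omega)\,d\sigma(\omega),$$
and the dual exponents are $p'=n+m$ and $q'=(n+m)/n$.

Let $g\ge0$ be Borel with $\|g\|_{q'}=1$. Then $\rho(\omega)=\int g(\omega,t)^{q'}dt$ is a probability density with respect to $\sigma$. For each $x$, Lemma 8 gives
$$D_m\,(T^*g(x))^{n+m}\le\int\Delta^m\prod_{i=1}^ng(\omega_i,x\cdot\omega_i)^{q'}\,d\sigma^{\otimes n}.$$
Integrate in $x$. The map $x\mapsto(x\cdot\omega_i)_{i\le n}$ has Jacobian $\Delta$, which is positive almost everywhere. Hence
$$D_m\|T^*g\|_{n+m}^{n+m}\le\int\Delta^{m-1}\prod_{i=1}^n\rho(\omega_i)\,d\sigma^{\otimes n}\le D_{m-1}.$$
The last step is Lemma 9 if $m>1$, and is an identity if $m=1$. Thus $\|T\|_{p\to q}^{n+m}\le D_{m-1}/D_m$.

It remains to evaluate this ratio. The absolute determinant of a standard Gaussian $n\times n$ matrix is distributed as a product of independent variables $\chi_1,\dots,\chi_n$. It is also $\Delta$ times the product of the column lengths, which are independent $\chi_n$ variables, independent of the directions. Comparing $s$-th moments gives
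$$D_s=c_n\,\Gamma\Big(\frac{n+s}2\Big)^{-n}\prod_{j=1}^n\Gamma\Big(\frac{j+s}2\Big),$$
with $c_n$ independent of $s$. Therefore
$$\frac{D_{m-1}}{D_m}=\frac{\Gamma(\frac m2)\,\Gamma(\frac{n+m}2)^{n-1}}{\Gamma(\frac{n+m-1}2)^n}=\frac{Z_{n-1}^{\,n}}{Z_n^{\,n-1}}.$$
This is (1.3) for $k=n-1$, and completes the proofs of Theorems 1 and 3. ∎

## References

[ALOV] N. Anari, K. Liu, S. Oveis Gharan, C. Vinzant, *Log-concave polynomials II: High-dimensional walks and an FPRAS for counting bases of a matroid*, Ann. of Math. 199 (2024). Numbering as in arXiv:1811.01816.

[BL] A. Baernstein II, M. Loss, *Some conjectures about $L^p$ norms of $k$-plane transforms*, Rend. Sem. Mat. Fis. Milano 67 (1997), 9–26.

[BCT] J. Bennett, A. Carbery, T. Tao, *On the multilinear restriction and Kakeya conjectures*, Acta Math. 196 (2006).

[BC] K. Bezdek, R. Connelly, *Pushing disks apart: the Kneser–Poulsen conjecture in the plane*, J. Reine Angew. Math. 553 (2002).

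[Bl] G. A. Bliss, *An integral inequality*, J. London Math. Soc. 5 (1930).

[BLL] H. J. Brascamp, E. H. Lieb, J. M. Luttinger, *A general rearrangement inequality for multiple integrals*, J. Funct. Anal. 17 (1974).

[BCM] S. Brazitikos, A. Carbery, F. McIntyre, *On some integral-geometric quantities related to transversality, curvature and visibility*, arXiv:2310.12789.

[BrL] S. Brazitikos, D.-M. Liakopoulos, *Sharp estimates for some integral-geometric quantities related to transversality, curvature and visibility*, arXiv:2511.18602.

[Bu] H. Busemann, *Volume in terms of concurrent cross-sections*, Pacific J. Math. 3 (1953).

[C1] M. Christ, *Estimates for the $k$-plane transform*, Indiana Univ. Math. J. 33 (1984), 891–910.

[C2] M. Christ, *Extremizers of a Radon transform inequality*, arXiv:1106.0719.

[CNV] D. Cordero-Erausquin, B. Nazaret, C. Villani, *A mass-transportation approach to sharp Sobolev and Gagliardo–Nirenberg inequalities*, Adv. Math. 182 (2004).

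[Dro] A. Drouot, *Sharp constant for a $k$-plane transform inequality*, Anal. PDE 7 (2014).

[Dru] S. W. Drury, *Generalizations of Riesz potentials and $L^p$ estimates for certain $k$-plane transforms*, Illinois J. Math. 28 (1984).

[F1] T. C. Flock, *Uniqueness of extremizers for an endpoint inequality of the $k$-plane transform*, arXiv:1307.6551.

[F2] T. C. Flock, *Smoothness of extremizers for certain inequalities of the Radon transform*, arXiv:2508.00783.

[FT] H. Furstenberg, I. Tzkoni, *Spherical functions and integral geometry*, Israel J. Math. 10 (1971).

[G] Y. Galanos, *Euler–Lagrange flow monotonicity for the Radon transform*, arXiv:2610.39818.

[L] E. H. Lieb, *Sharp constants in the Hardy–Littlewood–Sobolev and related inequalities*, Ann. of Math. 118 (1983), 349–374.

[M] R. J. McCann, *A convexity principle for interacting gases*, Adv. Math. 128 (1997).

[OS] D. M. Oberlin, E. M. Stein, *Mapping properties of the Radon transform*, Indiana Univ. Math. J. 31 (1982).

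[R] T. Royen, *A simple proof of the Gaussian correlation conjecture extended to multivariate gamma distributions*, Far East J. Theor. Stat. 48 (2014).

[Vi] C. Villani, *Topics in Optimal Transportation*, Amer. Math. Soc., 2003.

[Vo] A. Volčič, *Random Steiner symmetrizations of sets and functions*, Calc. Var. Partial Differential Equations 46 (2013).

[W] Y. Wang, *Endpoint bounds for the Born-Jordan distribution*, arXiv preprint, September 2026.
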